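\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\bdd}{\partial}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Sp}{\operatorname{Sp}}

\begin{document}

\title[Incompressible surfaces in random $3$-manifolds]{Far apart in the curve complex: incompressible surfaces in random $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Suppose a closed $3$-manifold is obtained from the genus $g$ Heegaard splitting of $S^3$ by regluing along a random word of length $n$. The distance of the new splitting grows linearly in $n$, so Hartshorn's theorem excludes incompressible surfaces of small genus. We show that those of large genus can be almost unavoidable.

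\medskip
{\bf Theorem:} For $g \geq 3$ and any finite symmetric generating set of the Torelli group, a random homology sphere is Haken with probability tending to $1$, and the least genus of an incompressible surface in it is comparable to $n$.
\medskip

A refinement of the construction applies to the original model of Dunfield and Thurston.

\medskip
{\bf Theorem:} Every finite symmetric generating set of the genus two mapping class group can be enlarged to one for which a random Heegaard splitting is Haken with probability tending to $1$.
\end{abstract}

\maketitle

\section{Introduction}

Suppose $V \cup_\Sigma W$ is the genus $g$ Heegaard splitting of $S^3$, and for $w \in \Mod(\Sigma)$ let $M(w)$ be the manifold obtained by regluing $W$ via $w$. If $w_n = s_1 \cdots s_n$, where the $s_i$ are chosen independently and uniformly from a finite symmetric generating set, then $M(w_n)$ is a random Heegaard splitting in the sense of Dunfield and Thurston \cite{DT}. If the $s_i$ are chosen instead from generators of the Torelli group $\II$, which is finitely generated when $g \geq 3$, then $M(w_n)$ is a random homology sphere (see \cite{LMW}). Does $M(w_n)$ contain an incompressible surface? We prove:

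\begin{itemize}
\item For every $g \geq 3$ and every finite symmetric generating set of $\II$, a random homology sphere is Haken with probability tending to $1$. The least genus of an incompressible surface in it grows linearly in $n$ (Theorem \ref{thm:torelli}).
\item For $g = 2$, every finite symmetric generating set of $\Mod(\Sigma)$ is contained in another for which $M(w_n)$ is Haken with probability tending to $1$ (Theorem \ref{thm:two}).
\end{itemize}

Earlier results might suggest the opposite. Hartshorn \cite{Ha} proved that an incompressible surface $Q$ forces every Heegaard splitting to have distance \cite{He} at most $2 - \chi(Q)$; Scharlemann \cite{Sc} extended this to compact manifolds, by bounding how far the boundary of an essential surface can lie from the meridians. Maher \cite{Ma} showed that the distance of a random splitting grows linearly. So surfaces of any fixed genus disappear as $n$ grows. Homology supplies no surfaces either, since a random splitting has first Betti number zero with probability tending to $1$ \cite{DT}. Distance alone cannot settle the matter: among manifolds with splittings of large distance, specially constructed ones are Haken \cite{Jo} and others are not \cite{Li2}. Our first result says that for homology spheres the inequality of Hartshorn and Scharlemann is {\em typically} sharp, up to a constant factor.

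The construction imitates the weak reduction of Casson and Gordon \cite{CG}. They compress $\Sigma$ along disjoint curves $a, b$ that bound disks on opposite sides. We ask only that $a$ and $b$ be null-homologous on opposite sides, and use spanning surfaces of least genus in place of the disks. Following the boundary compressions, in the manner of \cite{Sc}, we find that the resulting closed surface is incompressible as soon as two subsurface projections are at least $6$ (Theorem \ref{thm:criterion}). The constant does not depend on the genus of the spanning surfaces, and so the condition can be met by a subword of bounded length in the middle of a long random word.

Outside the Torelli group, the curves provided by such a subword will usually lie in the wrong homology classes. In genus two we repair this by letting the spanning surfaces be non-orientable, in a way that allows their homology class to be steered. We do not know whether the second result holds in higher genus, and it makes no assertion about a generating set prescribed in advance. It does show that no theorem valid for all generating sets can say that random $3$-manifolds are non-Haken.

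\section{Preliminaries and first steps}

Throughout, $\Sigma$ is a closed orientable surface of genus $g \geq 2$, a curve is an essential simple closed curve, and $d$ is distance in the curve complex. The meridians of handlebodies $V, W$ bounded by $\Sigma$ form sets $\VV, \WW$. Regular neighborhoods are denoted by $\eta$.

We use two kinds of subsurface projection \cite{MM2}. If $a$ is a non-separating curve, let $\Sigma_a$ be the closure of $\Sigma - \eta(a)$. For curves $x, y \neq a$, let $d_{\Sigma_a}(x,y)$ be the diameter, in the arc and curve complex of $\Sigma_a$, of the set of components of $x \cap \Sigma_a$ and of $y \cap \Sigma_a$. If $x, y$ both cross a curve $c$, let $d_c(x,y)$ be the diameter of the set of their lifts that span the compactified annular cover belonging to $c$; here two spanning arcs are adjacent if they have disjoint interiors.

If $F$ is a properly embedded, possibly one-sided, surface in an orientable $3$-manifold $Y$, let $Y|F$ be the closure of $Y - \eta(F)$ and let $\overline{F}$ be the frontier of $\eta(F)$.

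\begin{defin}
A {\em region} of $F$ is a component of $\bdd Y \cap (Y|F)$. A {\em bigon} for $F$ is a properly embedded disk in $Y|F$ whose boundary consists of an arc in $\overline{F}$ and an essential arc in a region. The latter arc is called a {\em base}.
\end{defin}

\begin{defin}
Let $Y$ be $\Sigma \times I$ or a handlebody bounded by $\Sigma$. Suppose $G \subset Y$ is a properly embedded oriented surface without closed components, and no component of $\bdd G$ is null-homotopic in $Y$. Then $G$ is {\em taut} if it maximizes Euler characteristic among all such surfaces with the same oriented boundary.
\end{defin}

Such surfaces have no disk components, so the maximum exists whenever the prescribed boundary is null-homologous in $Y$. A taut surface is incompressible, since compressing and then discarding closed components would raise $\chi$. Both ends of any base for a taut surface lie on the same side of it, as determined by the normal orientation.

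The first lemma is the outermost arc argument used in \cite[Section 2]{Sc}.

\begin{lemma} \label{lemma:exist}
Suppose $G \subset Y$ is taut and $x \subset \bdd Y$ is a curve that meets $\bdd G$ minimally and non-trivially. Suppose $x$ bounds a disk in $Y$, or is one end of a vertical annulus in $Y = \Sigma \times I$ whose other end misses $G$. Then one of the arcs in which $x$ meets the regions is a base.
\end{lemma}

\begin{proof}
Since $G$ is incompressible, we can remove the circles of intersection with $G$ that are inessential in the disk or annulus. All arcs of intersection have both ends on $x$. An outermost one cuts off a disk, which meets a region in an essential arc because $|x \cap \bdd G|$ is minimal.
\end{proof}

Next we show that two bases cannot fill more than half of $\Sigma$. The conclusion is in the spirit of the bounds on projections of disk sets in \cite{Li1} and \cite{MS}.

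\begin{lemma} \label{lemma:half}
Suppose $G \subset Y$ is taut and $R$ is a region that is incompressible in $Y$. Let $\delta, \epsilon \subset R$ be bases in minimal position, and suppose the union of $\delta$, $\epsilon$ and the circles of $\bdd R$ that they meet is connected. Let $U$ be obtained from a regular neighborhood $U_0$ of this union by adding all disk components of $R - U_0$. Then $-\chi(U) \leq g-1$.
\end{lemma}

\begin{proof}
Choose bigons $D, E$ with bases $\delta, \epsilon$ so that $D \cap E$ has as few components as possible. No component is a circle, or an arc with both ends on $\overline{G}$. For an innermost or outermost such component would cut off a subdisk of $D$ disjoint from $\delta$, and surgery on $E$ along that subdisk would give a bigon with base $\epsilon$ and fewer intersections. No component has both ends on $R$, for then subarcs of $\delta$ and $\epsilon$ would be homotopic rel endpoints in $Y$, hence in $R$, contrary to minimal position.

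So each component of $D \cap E$ runs from a point of $\delta \cap \epsilon$ to $\overline{G}$. Thus $D \cup E$ is a copy of $(\delta \cup \epsilon) \times I$ in which the fibers over the four endpoints are collapsed. Thicken it, together with the circles of $\bdd R = R \cap \overline{G}$ that it meets, and shrink the result slightly away from $\bdd R$. This gives a product $U_0 \times I \subset Y|G$ with $U_0 \times \{0\} \subset R$ and $U_0 \times \{1\} \subset \overline{G}$.

If a component $z$ of $\bdd U_0$ bounds a disk in $R$, then $z \times \{1\}$ bounds a disk in $\overline{G}$. That disk does not contain $U_0 \times \{1\}$, because $U_0$ contains a curve that is essential in $Y$. The two disks and $z \times I$ bound a ball, which misses $G$ since $G$ has no closed components. So the product extends to $U \times I$. As $U$ is connected, $U \times \{1\}$ lies on one side of $G$, and we regard it as a subsurface of $G$.

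Push the component of $\bdd Y$ containing $R$ slightly into $Y$, to get a copy $\Sigma'$ of $\Sigma$ that meets $U \times I$ in $U \times \{t\}$. Then
$$Z = (G - U \times \{1\}) \cup (\bdd U \times [t,1]) \cup (\Sigma' - U \times \{t\})$$
is an immersed surface. It can be oriented so that $\bdd Z = \bdd G$, and
$$\chi(Z) = \chi(G) + \chi(\Sigma) - 2\chi(U).$$
Its double curves are parallel to components of $\bdd G$. Oriented cut and paste along them yields an embedded surface with the same boundary and Euler characteristic. Any closed component of this surface contains a curve parallel to a component of $\bdd G$ or $\bdd U$. These are essential in $Y$, so the component is not a sphere, and discarding it does not lower $\chi$. Since $G$ is taut, $\chi(\Sigma) - 2\chi(U) \leq 0$.
\end{proof}

An essential arc in a four-holed sphere is disjoint from a unique non-peripheral curve, which we call its {\em slope}.

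\begin{cor} \label{cor:close}
Let $G$ and $R$ be as in Lemma \ref{lemma:half}.
\begin{enumerate}
\item If $R = \Sigma_a$, any two bases in $R$ are at distance at most $2$ in the arc and curve complex of $R$.
\item If $g = 2$ and $R$ is a four-holed sphere, all bases in $R$ have the same slope.
\end{enumerate}
\end{cor}

\begin{proof}
In both cases $-\chi(R) = 2g-2 > g-1$. In (1) we may assume that the two bases intersect. Then $U$ is neither an annulus nor isotopic to $R$, so some component of $\bdd U$ is non-peripheral in $R$, and it misses both bases. In (2), the slope of an arc lies in a neighborhood of the union of the arc and the boundary circles it meets. Distinct slopes intersect and fill $R$, so they would give a connected $U$ with $\chi(U) = \chi(R)$.
\end{proof}

The last preliminary is a sweep-out argument of the kind introduced in \cite{RS}; see \cite{Ba} for a general theory. We include the version that we need.

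\begin{lemma} \label{lemma:sweep}
Suppose $N$ is a compact orientable $3$-manifold, $F$ is a subsurface of $\bdd N$, and $(R, \bdd R) \subset (N, \operatorname{int} F)$ is an incompressible surface that divides $N$ into $N^-$ and $N^+$. Call an essential arc in $R$ {\em upper} (resp.\ {\em lower}) if, together with an arc in $F$, it bounds a disk in $N^+$ (resp.\ $N^-$). Suppose that arcs of both kinds exist, and that no upper arc can be isotoped off any lower arc. Then:
\begin{enumerate}
\item If $F$ is compressible in $N$, it has a compressing disk disjoint from $R$.
\item If $\Delta$ is a properly embedded disk for which $\bdd \Delta - F$ is one arc or the whole circle, there is a disk disjoint from $R$ whose boundary agrees with $\bdd \Delta$ outside $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ be a compressing disk for $F$, or a disk as in (2). Circles of $\Delta \cap R$ are inessential in $R$. Components of $\Delta \cap R$ that are inessential in $R$ can be removed by surgery on $\Delta$ along innermost and outermost disks in $R$; at each step we keep a disk whose boundary is essential in $F$ in case (1), and the disk containing $\bdd \Delta - F$ in case (2). So it is enough to isotope $\Delta$, fixing $\bdd N - F$, until no arc of $\Delta \cap R$ is essential in $R$. Suppose this cannot be done.

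In any transverse position of $\Delta$, consider the arcs of $\Delta \cap R$ that are essential in $R$. Among them choose an outermost one $\beta$, cutting off a subdisk that misses $\bdd \Delta - F$. The surgeries above, applied to this subdisk, show that $\beta$ is upper or lower. Label the position accordingly. The arcs of $\Delta \cap R$ are disjoint, so the hypothesis makes the label well defined.

The label is constant during a generic isotopy. Indeed, just before and just after a tangency, interior or on the boundary, $\Delta$ meets $R$ in the same patterns as two disjoint parallel copies of the tangent disk. So the arcs before can be isotoped off the arcs after.

Now let $D^+$ be a disk exhibiting an upper arc $\delta^+$. An isotopy supported near $D^+$ shrinks $D^+$ into a small neighborhood of a point of $F - \Delta$. The inverse isotopy moves $\Delta$ off $D^+$. In the resulting position $\beta$ misses $\delta^+$, so the label is upper. In the same way some position is labelled lower, a contradiction.
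\end{proof}

\section{Weak reduction without disks}

In this section $M = V \cup_\Sigma W$ is any closed orientable $3$-manifold. A {\em pair} $(a,b)$ will always mean two disjoint curves in $\Sigma$ whose union is non-separating.

\begin{defin}
Let $(a,b)$ be a pair and let $F \subset V$ be a connected surface, possibly one-sided and not a disk, with $\bdd F = a$. Then $F$ is {\em held by} $b$ if
\begin{itemize}
\item $\overline{F}$ and $\Sigma_a$ are incompressible in $V|F$,
\item $F$ has a bigon, and
\item every base is at distance at least $3$ from $b$ in the arc and curve complex of $\Sigma_a$.
\end{itemize}
\end{defin}

\begin{prop} \label{prop:closed}
Suppose $F \subset V$ has boundary $a$ and is held by $b$, and $F' \subset W$ has boundary $b$ and is held by $a$. Then
$$Q = (\Sigma - \eta(a \cup b)) \cup \overline{F} \cup \overline{F'}$$
is a closed, connected, separating, incompressible surface in $M$ of genus $g - \chi(F) - \chi(F')$.
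\end{prop}

\begin{proof}
$Q$ divides $M$ into $N = (V|F) \cup \eta(F')$ and $(W|F') \cup \eta(F)$. Connectedness and the genus are clear, and by symmetry it suffices to show that $Q$ is incompressible in $N$. Let $R$ be a properly embedded copy of $\Sigma_a$, pushed slightly into $V|F$. It divides $N$ into $N^- \cong V|F$ and
$$N^+ = (\Sigma_a \times I) \cup_A \eta(F'),$$
where $R = \Sigma_a \times \{0\}$ and $A = \eta(b) \times \{1\}$.

Consider a disk $E \subset N^+$ whose boundary lies in $R$, or lies in $Q$, or consists of one arc in each. We claim that no arc of $E \cap A$ spans $A$. The annulus $A$ is incompressible. So otherwise an outermost spanning arc would, after the usual surgeries, give a disk on one side of $A$ whose boundary misses $R$ and crosses $A$ exactly once. There is no such disk in $\Sigma_a \times I$, since its boundary would project to a null-homotopic loop meeting $b$ once. There is none in the $I$-bundle $\eta(F')$, since a path in $\overline{F'}$ joining the two ends of a fiber projects to an essential loop in $F'$. This proves the claim.

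Hence $E$ can be surgered off $A$, as at the start of the proof of Lemma \ref{lemma:sweep}, and then it lies in $\Sigma_a \times I$ or in $\eta(F')$. It follows that $R$ and $Q \cap N^+$ are incompressible in $N^+$, and that each upper arc can be isotoped off $b$. Conversely, an arc in $\Sigma_a - b$ joining the two boundary circles is an upper arc.

The lower arcs are the bases for $F$. They exist and are at distance at least $3$ from $b$, so none can be isotoped off an upper arc. Also $R$ is incompressible in $N^-$. By Lemma \ref{lemma:sweep}, if $Q$ compressed in $N$ it would compress in $N^+$ or in $N^-$. We have excluded the first, and the second is excluded because $\overline{F}$ is incompressible in $V|F$.
\end{proof}

\begin{thm} \label{thm:criterion}
Suppose $(a,b)$ is a pair such that
\begin{itemize}
\item $a$ is null-homologous in $V$ and $b$ is null-homologous in $W$,
\item $d(a, \VV) \geq 2$ and $d(b, \WW) \geq 2$, and
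\item $d_{\Sigma_a}(x,b) \geq 6$ for some $x \in \VV$ and $d_{\Sigma_b}(a,y) \geq 6$ for some $y \in \WW$.
\end{itemize}
Let $F \subset V$ and $F' \subset W$ be taut surfaces bounded by $a$ and $b$. Then $M$ contains a closed incompressible surface of genus $g - \chi(F) - \chi(F')$.
\end{thm}

\begin{proof}
Since $d(a,\VV) \geq 2$, the region $\Sigma_a$ is incompressible in $V$. By Lemma \ref{lemma:exist} some arc of $x \cap \Sigma_a$ is a base for $F$, and that arc is at distance at least $5$ from $b$. By Corollary \ref{cor:close} every base is at distance at least $3$ from $b$. So $F$ is held by $b$. Likewise $F'$ is held by $a$, and Proposition \ref{prop:closed} applies.
\end{proof}

\section{Random homology spheres are Haken} \label{sect:torelli}

We now build mapping classes that create large projections almost regardless of the word into which they are inserted. We do so in enough generality for Section \ref{sect:two}.

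The following facts will be used. The curve complex is Gromov hyperbolic, and a pseudo-Anosov map of $\Sigma$ or of $\Sigma_a$ acts loxodromically on the corresponding complex \cite{MM1}. Also, there is a constant $B$ such that:
\begin{itemize}
\item if a geodesic from $x$ to $y$ stays at distance at least $2$ from $a$ (resp.\ $c$), then $d_{\Sigma_a}(x,y) \leq B$ (resp.\ $d_c(x,y) \leq B$) \cite{MM2};
\item for a pair $(a,b)$ and a curve $y \neq a, b$, at least one of $d_{\Sigma_a}(b,y)$ and $d_{\Sigma_b}(a,y)$ is at most $B$ \cite{Be}.
\end{itemize}

\begin{defin}
A {\em site} $\sigma$ is a separating curve $c$ or a pair $(a,b)$. Suppose the curves $x, y$ are at distance at least $2$ from $\sigma$. Then $\sigma$ is {\em $K$-active between $x$ and $y$} if $d_c(x,y) \geq K$ in the first case, and if $d_{\Sigma_a}(x,b) \geq K$ and $d_{\Sigma_b}(a,y) \geq K$ in the second.

A {\em $K$-chain} is a sequence $\sigma_0, \ldots, \sigma_{p+1}$, whose ends are curves and whose other terms are sites, such that consecutive terms are at distance at least $10$ and each site $\sigma_j$ is $K$-active between every curve of $\sigma_{j-1}$ and every curve of $\sigma_{j+1}$.
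\end{defin}

A $K$-chain read backwards, with each pair reversed, is again a $K$-chain. The facts above have two immediate consequences for a site $\sigma$ that is $K$-active between $x$ and $y$.
\begin{itemize}
\item[(P1)] If $K > 2B$, every geodesic from $x$ to $y$ comes within distance $1$ of $\sigma$. Hence $d(x,y) \geq d(x,\sigma) + d(\sigma,y) - 2$.
\item[(P2)] If some geodesic from $x$ to $x'$ stays at distance at least $2$ from $\sigma$, for example if $d(x,x') \leq d(x,\sigma) - 2$, then $x$ and $x'$ can be exchanged at the cost of lowering $K$ by $B$. The same holds for $y$.
\end{itemize}
They give a standard local-to-global principle.

\begin{lemma} \label{lemma:sub}
If $K > 3B$, deleting any collection of sites from a $K$-chain leaves a $(K-2B)$-chain.
\end{lemma}

\begin{proof}
Fix a curve $x$ of $\sigma_i$. We show by induction on $j > i$ that $\sigma_j$ is $(K-B)$-active between $x$ and each curve of $\sigma_{j+1}$; by (P1) this gives $d(x,\sigma_{j+1}) \geq d(x,\sigma_j) + 8$. The case $j = i+1$ is the hypothesis. For larger $j$, induction gives $d(x,x') \leq d(x,\sigma_j) - 7$ for each curve $x'$ of $\sigma_{j-1}$, so (P2) allows us to replace $x'$ by $x$. In the same way a curve of $\sigma_{j+1}$ can be replaced by a curve of any later term, at a further cost of $B$.
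\end{proof}

Return to the splitting $V \cup_\Sigma W$ of $S^3$, fix a curve $o \in \VV \cap \WW$, and put $K_0 = 6B + 8$. The next lemma produces a Schottky set; the way we use it follows Gou\"ezel \cite{Go}.

\begin{lemma} \label{lemma:insert}
Suppose we are given sites $\tau_1, \ldots, \tau_p$ and positive integers $q, L_0$. Then there are a number $L \geq L_0$, elements $u_1, \ldots, u_q \in \II$, sites $\sigma_i^\theta$ in the $\II$-orbit of $\tau_i$, and for each curve $x$ a set $X(x) \subset \{1, \ldots, q\}$ with at most one element, such that:
\begin{enumerate}
\item The $u_\theta$ are conjugate in $\II$ and the $2q$ elements $u_\theta^{\pm 1}$ are distinct.
\item $d(o, u_\theta o) \leq L$, and each curve of $\sigma_i^\theta$ is within $L$ of both $o$ and $u_\theta o$.
\item If $\theta \notin X(x) \cup X(y)$, then $x, \sigma_1^\theta, \ldots, \sigma_p^\theta, u_\theta y$ is a $K_0$-chain.
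\item If $\theta \notin X(x)$, then $d(x, u_\theta^{\pm 1} o) \geq d(x,o) + 0.9L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Thurston's construction \cite{Th}, applied to two separating curves of $\Sigma$ that fill $\Sigma$ or $\Sigma_a$, shows that $\II$ contains a pseudo-Anosov map of $\Sigma$ and, for each non-separating $a$, a map $\phi_a$ that is supported and pseudo-Anosov on $\Sigma_a$. Choose pseudo-Anosov maps $\psi_1, \ldots, \psi_q \in \II$ that are conjugate in $\Mod(\Sigma)$ and have disjoint pairs of fixed points at infinity. Let $\ell$ be their common stable translation length. After moving each $\tau_i$ by an element of $\II$, we may assume that consecutive ones are at distance at least $12$.

Let $m$ be a large integer. If $\tau_i$ is a curve, let $f_i$ be the $m$-th power of its Dehn twist and let $e_i = 1$. If $\tau_i = (a,b)$, let $f_i = \phi_a^m \phi_b^m$ and $e_i = \phi_a^m$. Put
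$$\omega = f_1 \cdots f_p, \qquad \sigma_i = f_1 \cdots f_{i-1} e_i \tau_i.$$
We claim that $m$ can be chosen so that, for every $\theta$ and all large $k$,
\begin{equation} \label{eq:chain}
\psi_\theta^{-k} o,\ \sigma_1, \ldots, \sigma_p,\ \omega \psi_\theta^{-k} o
\end{equation}
is a $(K_0 + 2B)$-chain.

To see this at $\sigma_i$, apply $(f_1 \cdots f_{i-1}e_i)^{-1}$. The site becomes $\tau_i$. A curve of the preceding term becomes $e_i^{-1}x$ and a curve of the following term becomes $e_i^{-1}f_i y$, where each of $x, y$ either is within distance $1$ of a curve of $\tau_{i \pm 1}$ or equals $\psi_\theta^{-k}o$. In either case its projections to the subsurfaces belonging to $\tau_i$ lie in a bounded set independent of $m$ and of large $k$. (In the second case this is because a tail of the quasi-geodesic $\psi_\theta^{-k}o$ stays far from $\tau_i$.) So the projection distances in the definition of activity tend to infinity with $m$, uniformly in large $k$. Consecutive terms are at distance at least $12 - 2$. This proves the claim, and we fix $m$.

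Now let $k$ be large, and write $O(1)$ for quantities bounded independently of $k$, $x$ and $y$. Put
$$h_\theta = \psi_\theta^k, \qquad u_\theta = h_\theta \omega h_\theta^{-1}, \qquad \sigma_i^\theta = h_\theta \sigma_i.$$
Applying $h_\theta$ to (\ref{eq:chain}) gives a $(K_0+2B)$-chain from $o$ to $u_\theta o$. Its sites lie within $O(1)$ of both $h_\theta o$ and $u_\theta h_\theta o$, and $d(o, h_\theta o) = \ell k + O(1)$. So (2) holds for some $L = 2\ell k + O(1)$.

For $\theta \neq \theta'$ the Gromov products $(h_\theta o, h_{\theta'} o)_o$ are $O(1)$. By hyperbolicity there is a $C$, independent of $k$, for which
$$X(x) = \{\theta : (x, h_\theta o)_o > C\}$$
has at most one element. If $\theta \notin X(x)$, a geodesic from $o$ to $x$ stays at distance at least $\ell k - O(1)$ from $h_\theta o$, and $d(x, h_\theta o) \geq d(x,o) + \ell k - O(1)$. Apply this also to $y$, translating by $u_\theta$. Then (P2) gives (3), and Lemma \ref{lemma:sub} and (P1) give
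$$d(x, u_\theta y) \geq d(x,o) + d(o,y) + 2\ell k - O(1).$$
Since $X(o)$ is empty, taking $y = o$ or $x = o$ proves (4).

Finally, by (P1) a geodesic from $o$ to $u_\theta^{\pm 1} o$ passes within $O(1)$ of $h_\theta o$, so $X(u_\theta^{\pm 1}o) = \{\theta\}$. As $\II$ is torsion-free, (1) follows.
\end{proof}

The splitting of $M(w)$ has meridian sets $\VV$ and $w\WW$. We need one result on random walks.

\begin{thm}[Maher \cite{Ma}; see also \cite{LMW}] \label{thm:maher}
Suppose $w_n$ is the random walk of a symmetric probability measure whose support is a finite generating set of $\Mod(\Sigma)$ or of $\II$. Then there is an $\ell_0 > 0$ such that $d(\VV, w_n\WW) \geq \ell_0 n$ with probability tending to $1$.
\end{thm}

In particular $M(w_n)$ is irreducible with probability tending to $1$, by Haken's lemma. Since $o \in \VV \cap \WW$, applying Theorem \ref{thm:maher} to $w_t$ and to $w_t^{-1}w_n$ also shows that, for each fixed $r$,
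\begin{equation} \label{eq:far}
\mathbb{P}\big[\, d(w_t o, \VV \cup w_n\WW) \leq r \,\big] \to 0 \quad \text{as } \min(t, n-t) \to \infty.
\end{equation}

Here is the first main result.

\begin{thm} \label{thm:torelli}
Suppose $g \geq 3$ and $\mu$ is a symmetric probability measure whose support is a finite generating set of $\II$. Then there are constants $C_2 > C_1 > 0$ such that, with probability tending to $1$, the homology sphere $M(w_n)$ is Haken and the least genus of a closed incompressible surface in it lies between $C_1 n$ and $C_2 n$.
\end{thm}

\begin{proof}
The standard diagram of $S^3$ contains a pair $(a_0, b_0)$ with $a_0 \in \VV$ and $b_0 \in \WW$. Fix $q$ and apply Lemma \ref{lemma:insert} to this single site. Being conjugate, the $u_\theta$ can be written as words in the generators whose lengths have the same parity. After padding with words $ss^{-1}$ they have a common length $k$. So
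$$\mu^{*k} = \kappa \nu + (1-\kappa)\nu',$$
where $\kappa > 0$, $\nu$ is uniform on $\{u_1, \ldots, u_q\}$ and $\nu'$ is a probability measure. Choose $J$ with $(1-\kappa)^J < 1/q$.

Divide the $Jk$ steps following time $\lfloor n/2 \rfloor$ into $J$ blocks, and sample the product of each block by first choosing between $\nu$ and $\nu'$. With probability greater than $1 - 1/q$ some block uses $\nu$. The first such block gives a factorization $w_n = v u_\theta v'$, in which $\theta$ is uniform and independent of $(v, v')$. With conditional probability at least $1 - 2/q$ we have $\theta \notin X(v^{-1}o) \cup X(v'o)$. In that case the pair $(a,b) = v\sigma_1^\theta$ is $K_0$-active between $o \in \VV$ and $w_n o \in w_n\WW$.

The distance from this pair to $w_{\lfloor n/2 \rfloor}o$ is bounded independently of $n$. So by (\ref{eq:far}) the pair is at distance at least $2$ from both meridian sets, except with probability tending to $0$. All the maps involved act trivially on homology, so $a$ and $b$ are null-homologous in the respective handlebodies. Hence Theorem \ref{thm:criterion} applies with probability at least $1 - 3/q - o(1)$.

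To estimate the genus, note that for each generator $s$ the homologous curves $a_0 \times \{0\}$ and $sa_0 \times \{1\}$ cobound a taut surface in $\Sigma \times I$, and likewise for $b_0$. Let $C$ bound $-\chi$ for these finitely many surfaces. Stack their translates along the word $v$, cap off with a meridian disk bounded by $a_0$, and add a last surface running from $va_0$ to $a$, which is a translate of one of $q$ fixed surfaces. Do the same for $b$ along $v'$. Comparison with these surfaces shows that
$$-\chi(F) - \chi(F') \leq Cn + C',$$
where only $C'$ depends on $q$. So for large $n$ the genus is at most $C_2 n$, with $C_2 = C+1$. As $q$ was arbitrary, the probability of this conclusion tends to $1$.

The lower bound follows from Theorem \ref{thm:maher} and Hartshorn's theorem \cite{Ha}, \cite[Theorem 3.1]{Sc}, that the distance of a splitting is at most twice the genus of any closed incompressible surface.
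\end{proof}

\section{Changing the homology class} \label{sect:flip}

From now on $g = 2$. Let $H = H_1(\Sigma; \ZZ)$. A separating curve $c$ cuts $\Sigma$ into one-holed tori $T_1, T_2$, and $H = H_1(T_1) \oplus H_1(T_2)$. The {\em flip} $\iota_c \in \Sp(4,\ZZ)$ acts as $1$ on one summand and $-1$ on the other. Either choice is allowed, and signs of homology classes will play no role. The next theorem says that, in Theorem \ref{thm:criterion}, the homology class may be flipped at any separating curve about which the splitting twists enough.

\begin{thm} \label{thm:flip}
Suppose $M = V \cup_\Sigma W$ is any genus two splitting, $x \in \VV$, $y \in \WW$, and
$$x,\ c_1, \ldots, c_r,\ (a,b),\ c'_s, \ldots, c'_1,\ y$$
is an $8$-chain whose sites are at distance at least $3$ from $\VV \cup \WW$. Suppose there are classes $\alpha_0, \ldots, \alpha_r \in H$ such that $\alpha_0$ is trivial in $H_1(V)$, $\alpha_r = [a]$, and
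$$\alpha_j = \iota_{c_j}\alpha_{j-1} \neq \pm\alpha_{j-1} \qquad (1 \leq j \leq r).$$
Suppose the same holds for $W$, the $c'_j$ and $b$. Then $M$ contains a closed incompressible surface of genus at least two.
\end{thm}

\begin{proof}
By Proposition \ref{prop:closed} and symmetry, it suffices to find a surface in $V$ with boundary $a$ that is held by $b$. Write $c_0 = x$ and $c_{r+1} = \gamma_{r+1} = a$.

For $1 \leq j \leq r$, the class $\alpha_{j-1}$ has a non-zero component in each of the two tori bounded by $c_j$. Represent each component by a family of parallel, coherently oriented curves in its torus, and let $\gamma_j$ be the union of the two families. Reversing the orientation of one family makes $\gamma_j$ represent $\alpha_j$. The complement of $\gamma_j$ consists of annuli and one four-holed sphere $R_j$, which contains $c_j$.

Let $G_0 \subset V_0 = V$ be a taut surface bounded by $\gamma_1$, oriented to represent $\alpha_0$. This makes sense, and the regions of $G_0$ are incompressible in $V$, because the first site is at distance at least $3$ from $\VV$. For $1 \leq j \leq r$, attach a collar to get $V_j = V_{j-1} \cup (\Sigma \times [j-1,j])$. Let $G_j$ be a taut surface in this collar running from $\gamma_j \times \{j-1\}$ to $\gamma_{j+1} \times \{j\}$, both oriented to represent $\alpha_j$. Put
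$$F_j = G_0 \cup \cdots \cup G_j \subset V_j.$$
The orientations of the pieces do not match, and $F_j$ may be one-sided.

\medskip
{\bf Claim 1:} At the level where they meet, both $G_{j-1}$ and $G_j$ have bases, and no base of one can be isotoped off a base of the other.
\medskip

A spanning arc of an annular region joins opposite sides of the oriented surface, so all bases lie in $R_j$. By Corollary \ref{cor:close} those of $G_j$ have a common slope $z^+$, and those of $G_{j-1}$ have a common slope $z^-$.

The curve $c_{j+1}$ can be made disjoint from $\gamma_{j+1}$, and it crosses $\gamma_j$ because it is far from $c_j$. Put it in minimal position with $\gamma_j \cup c_j$. By Lemma \ref{lemma:exist} it contains a base $\delta$ for $G_j$. An essential arc in a one-holed torus crosses a coherently oriented family of curves always in the same direction, whereas the ends of $\delta$ lie on the same side of $G_j$. So $\delta$ crosses $c_j$, and $z^+ \neq c_j$. It follows that $z^+$ and all bases for $G_j$ at this level cross $c_j$ essentially. The same argument, with $c_{j-1}$, applies to $G_{j-1}$.

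Pass to the annular cover belonging to $c_j$. A lift of a base that crosses the core ends on two lifts of $\gamma_j$. These cut off half-planes that miss every spanning lift of $z^{\pm}$. Extending the lift by rays in these half-planes gives a spanning arc, disjoint from the spanning lifts of the slope of the base. A spanning lift of $c_{j+1}$ is such an extension of a lift of $\delta$, and similarly for $c_{j-1}$. If bases $\epsilon^+$ for $G_j$ and $\epsilon^-$ for $G_{j-1}$ were disjoint, their extensions could be chosen disjoint as well. Then lifts of
$$c_{j-1},\ z^-,\ \epsilon^-,\ \epsilon^+,\ z^+,\ c_{j+1}$$
would form a path of length $5$, giving $d_{c_j}(c_{j-1}, c_{j+1}) \leq 7$. This contradiction proves Claim 1.

\medskip
{\bf Claim 2:} $\overline{F_j}$ and the regions of $F_j$ are incompressible in $V_j|F_j$, and every base for $F_j$ is a base for $G_j$.
\medskip

This is true for $j = 0$. For the inductive step let $N = V_j|F_j$ and let $R$ be the union of the regions of $F_{j-1}$. It divides $N$ into $N^- = V_{j-1}|F_{j-1}$ and $N^+ = (\Sigma \times [j-1,j])|G_j$, and is incompressible in each. By induction and Claim 1, Lemma \ref{lemma:sweep} applies, with $\overline{F_j}$ as the subsurface of $\bdd N$. A compressing disk for $\overline{F_j}$ would therefore give one for $\overline{F_{j-1}}$ or for $G_j$, which is impossible. A bigon for $F_j$, or a compressing disk for one of its regions, can be replaced by one in $N^+$ with the same base or boundary. Since the regions are incompressible in $\Sigma \times [j-1,j]$, Claim 2 follows.

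\medskip
Let $F = F_r$ and identify $V_r$ with $V$. No piece $G_j$ has a disk component, so each component of $F$ has $\chi \leq 0$. The surface $\overline{F}$ is incompressible in both $V|F$ and $\eta(F)$, hence in the handlebody $V$. So $F$ has no closed components and, since $\bdd F = a$, it is connected. By Lemma \ref{lemma:exist}, an arc of $c_r \cap \Sigma_a$ is a base for $G_r$, and so for $F$. By Claim 2 and Corollary \ref{cor:close}, every base for $F$ is within distance $2$ of this arc. As $d_{\Sigma_a}(c_r, b) \geq 8$, the surface $F$ is held by $b$.
\end{proof}

Let $\Lambda \subset \Sp(4,\ZZ)$ be the subgroup generated by all flips. It is normal and not central, so it has finite index, by the normal subgroup theorem \cite{Mar}. It acts trivially on $H/2H$. Call two classes {\em compatible} if their images in $H/2H$ are non-zero, distinct and orthogonal.

\begin{lemma} \label{lemma:euclid}
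If $\alpha, \beta \in H$ are primitive and compatible, there are $\lambda \in \Lambda$ and a pair $(a,b)$ with $[a] = \alpha$ and $[b] = \lambda\beta$.
\end{lemma}

\begin{proof}
Choose a flip $\iota$ with eigenspaces $H', H''$ so that $\alpha \in H'$. For $e \in H'$ and $f \in H''$, the map
$$E_{e,f}(\xi) = \xi + (\xi \cdot e) f + (\xi \cdot f) e$$
is symplectic, and $\iota E_{e,f} \iota = E_{e,f}^{-1}$. Hence $E_{e,f}^2 = (E_{e,f}\, \iota\, E_{e,f}^{-1})\, \iota$ lies in $\Lambda$.

Write $\beta = mu + nv$ with $u \in H'$ and $v \in H''$ primitive. Then $m, n$ are coprime. Compatibility implies that $mu$ is congruent to $0$ or $\alpha$ mod $2$, and that $n$ is odd. Choose $u^* \in H'$ and $v^* \in H''$ with $u \cdot u^* = v \cdot v^* = 1$. The maps $E_{u,v^*}^{\pm 2}$ replace $m$ by $m \pm 2n$, and the maps $E_{u^*,v}^{\pm 2}$ replace $n$ by $n \pm 2m$. One of these moves lowers $|m| + |n|$ unless $m = 0$ or $|m| = |n|$. So we may assume $n = \pm 1$.

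Now $E_{e,v^*}^2$ changes the $H'$-component of $\beta$ by $\pm 2e$ and leaves the $H''$-component primitive. Choose $e$ so that the $H'$-component becomes $0$ or $\alpha$. Then $\alpha$ and the new class are a basis for a Lagrangian summand of $H$. Since $\Mod(\Sigma)$ maps onto $\Sp(4,\ZZ)$, they are represented by a pair.
\end{proof}

\section{Random genus two manifolds can be Haken} \label{sect:two}

Here is the second main result. The plan is to add so many Torelli elements to the generating set that chances to flip arrive faster than the other generators can disturb the homology.

\begin{thm} \label{thm:two}
Suppose $g = 2$ and $T$ is a finite symmetric generating set of $\Mod(\Sigma)$. Then there is a finite symmetric set $T' \supset T$ such that, for the simple random walk $w_n$ with steps in $T'$, the manifold $M(w_n)$ is Haken with probability tending to $1$.
\end{thm}

\begin{proof}
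{\bf Step 1: The generating set.} For $A \in \Sp(4,\ZZ)$, let $|A|$ be word length with respect to the image of $T$. Choose $D$ so that each coset of $\Lambda$ has a representative of length at most $D$, and let $\Lambda_0$ be the finite set of $\lambda \in \Lambda$ with $|\lambda| \leq 2D+1$. Then
\begin{equation} \label{eq:reduce}
\text{if } |A| > D, \text{ there is a } \lambda \in \Lambda_0 \text{ with } |\lambda A| < |A|.
\end{equation}
Indeed, we can replace the first $D+1$ letters of a shortest word for $A$ by the representative of their coset.

In the kernel of $H \to H_1(V)$ choose a set $\mathcal{A}$ of three primitive classes, representing its non-zero elements mod $2$. Choose $\mathcal{B}$ in the same way for $W$. Let $\mathcal{P}$ be the finite set of all compatible $(A\alpha, A'\beta)$ with $\alpha \in \mathcal{A}$, $\beta \in \mathcal{B}$ and $|A|, |A'| \leq D$. Lemma \ref{lemma:euclid} assigns to each member of $\mathcal{P}$ an element of $\Lambda$ and a pair of curves. Let $\Lambda_1$ be the set of these elements and $\mathbf{p}$ a list of these pairs.

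Let $\mathbf{c}$ be a finite palindromic list of separating curves such that every element of $\Lambda_0 \cup \Lambda_1$ is, up to sign, the composition of the flips along some sublist. Apply Lemma \ref{lemma:insert} to the list $\mathbf{c}, \mathbf{p}, \mathbf{c}$ followed by its reverse. Take $L_0 \geq 20$ with $L_0 \geq d(o,so)$ for all $s \in T$, and take $q$ so large that
$$\frac{|T|+2}{|T|+2q} \leq \frac{1}{1000}.$$
Enlarging $L_0$ if necessary, no $u_\theta$ lies in $T$. Put $T' = T \cup \{u_1^{\pm 1}, \ldots, u_q^{\pm 1}\}$.

To $u_\theta^{-1}$ we attach the sites $u_\theta^{-1}\sigma_i^\theta$, read backwards. Since the list equals its own reverse, conclusions (2) and (3) of the lemma then hold for $u_\theta^{-1}$ too, with the same list of $\II$-orbits.

\medskip
{\bf Step 2: A long chain.} Write $w_t = s_1 \cdots s_t$. Call a time $t \leq n$ {\em forward bad} if $s_t \in T$, or if $s_t = u_\theta^{\pm 1}$ with $\theta \in X(w_{t-1}^{-1}o)$. Call it {\em backward bad} if $s_t = u_\theta^{\pm 1}$ with $\theta \in X(w_t^{-1}w_n o)$. Conditioned on the earlier steps, the first event has probability at most $1/1000$. So does the second, conditioned on the later steps. Each count is therefore dominated by a binomial variable, and with probability tending to $1$ there are at most $n/500$ bad times of each kind.

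By (\ref{eq:far}) and Markov's inequality, with probability tending to $1$ there are also at most $n/500$ times with $d(w_t o, \VV \cup w_n\WW) \leq L+3$. Assume from now on that these three bounds hold, that $M(w_n)$ is irreducible, and that $n$ is large. The rest of the argument is deterministic.

Let $\rho_t = d(o, w_t o)$. It changes by at most $L$ at each step, and by Lemma \ref{lemma:insert}(4) it increases by at least $0.9L$ unless the step is forward bad. So $\rho_n \geq 0.8Ln$. For $1 \leq i \leq n/5$ let $t_i$ be the first time at which $\rho_t \geq 4Li$. These times are strictly increasing. Discard those of the three exceptional kinds, and call the rest {\em selected}. There are at least $n/10$ selected times.

For a selected time $t$, translate the sites of $s_t$ by $w_{t-1}$. By Lemma \ref{lemma:insert}, they form a $K_0$-chain from $o$ to $y = w_n o$, and they are at distance at least $3$ from both meridian sets. If $t = t_i$, their distances from $o$ lie in $[4Li - L, 4Li + 2L]$.

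Suppose $\sigma$ is a site of one selected time and $\sigma'$ is a site of a later one. Then $d(o,\sigma') \geq d(o,\sigma) + 20$. So by (P2), a curve of $\sigma$ can replace $o$ in the activity condition for $\sigma'$. Also, for a curve $y'$ of $\sigma'$, Lemma \ref{lemma:sub} and (P1) give
$$d(y,y') \leq d(o,y) - d(o,\sigma') + 3 \leq d(y,\sigma) - 2,$$
so $y'$ can replace $y$ in the activity condition for $\sigma$. Hence the sites of all the selected times, taken in order, form a single $(K_0 - 2B)$-chain from $o$ to $y$.

\medskip
{\bf Step 3: Steering.} Choose $\alpha \in \mathcal{A}$ and $\beta \in \mathcal{B}$ with $\alpha$ and $w_n\beta$ compatible. This is possible for any $\alpha$: mod $2$, the Lagrangian plane spanned by $w_n\mathcal{B}$ either misses $\alpha$ and contains a non-zero vector orthogonal to it, or contains $\alpha$ and two other such vectors.

Define matrices $A_t$, starting with $A_0 = 1$, as follows.
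\begin{itemize}
\item If $s_t \in T$, let $A_t = s_t^{-1}A_{t-1}$.
\item If $t$ is selected and $|A_{t-1}| > D$, let $A_t = \lambda A_{t-1}$ with $\lambda$ as in (\ref{eq:reduce}). Call such a time {\em busy}.
\item Otherwise let $A_t = A_{t-1}$.
\end{itemize}
The class $w_t A_t \alpha$ changes only at busy times. At such a time it changes by $w_{t-1}\lambda w_{t-1}^{-1}$, which up to sign is a composition of flips along some of the sites of that time, in order. The length $|A_t|$ increases only when $s_t \in T$, and then by at most $1$, and it decreases at each busy time. So there are at most $n/500$ busy times.

Run the same process backwards from $A'_n = 1$, putting $A'_{t-1} = s_t A'_t$ when $s_t \in T$, to steer the class $w_t A'_t \beta$. It too has at most $n/500$ busy times.

Some selected time $t$ is therefore busy for neither process. Since $s_t \in \II$ and flips are trivial mod $2$, we have $(A_{t-1}\alpha, A'_t\beta) \in \mathcal{P}$. Let $(a,b)$ be the corresponding pair in the first copy of $\mathbf{p}$ among the sites of time $t$, and let $\lambda$ be the corresponding element of $\Lambda_1$. Then
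$$[a] = w_{t-1}A_{t-1}\alpha, \qquad [b] = w_t \lambda A'_t \beta.$$
Up to sign, the first class is obtained from $\alpha$ by flips along sites preceding $(a,b)$, in order. The second is obtained from $w_n\beta$ by flips along sites following $(a,b)$, in reverse order; the factor $\lambda$ is supplied by the copy of $\mathbf{c}$ that follows $\mathbf{p}$ at time $t$.

Delete from the long chain all sites other than $(a,b)$ and those at which these flips are made. Delete also any site whose flip changes the current class by at most a sign. By Lemma \ref{lemma:sub} what remains is a $(K_0 - 4B)$-chain, hence an $8$-chain. It satisfies the hypotheses of Theorem \ref{thm:flip}, and so $M(w_n)$ is Haken.
\end{proof}

The main obstacle to extending Theorem \ref{thm:two} to higher genus is Claim 1 in Section \ref{sect:flip}. When $g > 2$, Lemma \ref{lemma:half} leaves room for a base that lies within a single handle, and twisting about the boundary of the handle has no effect on such a base.

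\end{document}
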